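\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gr}{\mathbb G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Mass}{\mathbf M}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}

\title[Rigidity of tori with minimal foliations]
{Rigidity of Tori with Minimal Foliations\\ of Higher Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
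We prove a rigidity theorem of Hopf type for minimal surfaces. Let $g$ be a smooth metric on $\T^N$, $N\ge4$. If the least area in every real two-dimensional homology class is attained by finitely many measured foliations, each smoothly conjugate to an affine one, then $g$ is flat. We also prove that a metric with the marked area spectrum of a flat torus is flat as soon as it has one such minimizing foliation with dense leaves. Neither theorem assumes smallness, symmetry, or a curvature bound, and both fail for $N=3$. Near a flat metric, we show that Bangert's question on foliations by area-minimizing tori has a positive answer in every codimension at least two. The global proofs combine the convex geometry of calibrations with unique continuation.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T^N=\R^N/\Z^N$, and call a metric on $\T^N$ \emph{constant} if it is translation invariant. For a constant metric, the translates of any $m$-plane $P$ form a foliation with area-minimizing leaves. When $P$ is Diophantine, this foliation survives small perturbations of the metric. This was proved by Moser \cite{Moser} in codimension one, and by Nguyen \cite{NguyenKAM} in every codimension, together with the existence of a calibration. We study the converse problem: which metrics keep all of these foliations?

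For $m=1$, the classical answer is that only flat metrics do. A torus without conjugate points is flat, by Hopf \cite{Hopf} for $N=2$ and by Burago and Ivanov \cite{BI} in general. Innami \cite{Innami} showed that a two-torus foliated by closed geodesics in every primitive class is flat. In his ICM address, Bangert \cite[p.~462]{BangertICM} asked whether a torus foliated by minimal tori in every primitive class of codimension one must be flat. Marques, Neves and Sun \cite{MNS} and Nguyen \cite{NguyenNorm} recently found counterexamples for all $N\ge3$.

A related problem asks whether a flat metric is determined by its \emph{marked $m$-area spectrum}, the function that assigns to each integral homology class its least area. Bangert \cite{BangertRays} proved this for $N=2$. Marques, Neves and Sun \cite{MNS} proved it near a flat metric for $1\le m\le N-2$, and left the global problem open. In the range $2\le m\le N-2$, we know of no earlier global rigidity theorem for either problem. The arguments for geodesics use the invariant Liouville measure, and the theory of hypersurfaces uses the ordering of leaves. Neither is available in this range.

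In this paper, we prove global theorems for surfaces of arbitrary codimension, and a local theorem for all $m\le N-2$. We identify $H_m(\T^N;\R)$ with $\Lambda^m\R^N$. A \emph{cycle} is a closed real current of finite mass, and the \emph{stable norm} $\|a\|_g$ is the least mass of a cycle in the class $a$. Let $a\ne0$ be simple, with plane $P$, and let $\Phi$ be a smooth diffeomorphism homotopic to the identity. The foliation $\{\Phi(z+P)\}$ carries the cycle
\[
 T_{\Phi,a}(\alpha)=\int_{\T^N}(\Phi^*\alpha)(a)\,dz,
\]
where $dz$ is the Haar probability measure. Its class is $a$. For $2\le m\le N-2$ most classes are not simple, so even a flat metric needs several foliations to represent them.

\begin{Def}\label{def:total}
A simple class $a\neq0$ is \emph{foliated} if $\Mass_g(T_{\Phi,a})=\|a\|_g$ for some $\Phi$. The metric $g$ is \emph{totally foliated in dimension $m$} if every nonzero class $a\in H_m(\T^N;\R)$ is a finite sum of foliated classes $a_j$ with $\|a\|_g=\sum_j\|a_j\|_g$.
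\end{Def}

Equivalently, every extreme point of the unit ball of the stable norm is foliated. For a constant metric, this ball is the convex hull of the unit simple $m$-vectors, so constant metrics are totally foliated in every dimension. Our main theorem is the converse for surfaces.

\begin{Th}\label{thm:main}
Let $N\ge4$. A smooth metric on $\T^N$ is totally foliated in dimension two if and only if it is flat.
\end{Th}

Call a plane \emph{totally irrational} if no nonzero integer covector vanishes on it, that is, if it is dense in $\T^N$. When the stable norm is known to be that of a flat metric, one foliation is enough.

\begin{Th}\label{thm:spectrum}
Let $N\ge4$, let $g$ be a smooth metric on $\T^N$, and let $g_0$ be a constant metric. Suppose that $e\in H_2(\T^N;\R)$ is foliated for $g$, that its plane is totally irrational, and that $\|\cdot\|_g=\|\cdot\|_{g_0}$ on a neighborhood of $e$ in $H_2(\T^N;\R)$. Then $g$ is isometric to $g_0$ by a diffeomorphism homotopic to the identity.
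\end{Th}

The marked area spectrum determines the stable norm \cite[\S5.8]{Federer}. Hence a nonflat torus with a flat marked $2$-area spectrum, if one exists, has none of the calibrated Diophantine foliations of \cite{NguyenKAM}. These foliations exist for all metrics near $g_0$, so Theorem~\ref{thm:spectrum} also recovers the local rigidity of the marked $2$-area spectrum from \cite{MNS}.

Our last theorem concerns Bangert's hypothesis itself, which involves only rational planes. For a rational $m$-plane $P$, write $T_P=P/(P\cap\Z^N)$.

\begin{Th}\label{thm:local}
Let $1\le m\le N-2$ and let $g_0$ be a constant metric. There exist $r_0$ and $\varepsilon>0$ with the following property. Let $g$ be a smooth metric with $\|g-g_0\|_{H^{r_0}}<\varepsilon$. Suppose that, for every rational $m$-plane $P$, the supports of the integral cycles of least $g$-mass in the class $[T_P]$ cover $\T^N$. Then $g$ is flat.
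\end{Th}

In particular, every nonflat metric near $g_0$ loses the area-minimizing foliation of some rational $m$-plane.

\begin{Rem}
The restrictions on the dimensions are necessary. Consider the metrics $\varrho(t)^2dt^2+h_t$ of \cite{MNS,NguyenNorm}, where $h_t$ is a loop of constant metrics of determinant one on $\T^{N-1}$. The construction in \cite[\S3]{NguyenNorm} applies to real classes, and shows that every class of codimension one is foliated. These metrics can be nonflat and arbitrarily close to a flat metric, and for $N=3$ they can have a Euclidean stable norm. Thus Theorems~\ref{thm:main} and~\ref{thm:spectrum} fail for $N=3$, and Theorem~\ref{thm:local} fails for $m=N-1\ge2$.
\end{Rem}

\begin{Rem}
We do not settle the global problems in full. Theorem~\ref{thm:main} asks for smooth conjugacies and involves the nonsimple classes, so its hypothesis is stronger than that of Theorem~\ref{thm:local}. We cannot remove the foliation from Theorem~\ref{thm:spectrum}. Our global proofs use $m=2$ in Lemma~\ref{lem:calibrations}, and the cases $3\le m\le N-2$ remain open.
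\end{Rem}

\medskip
\noindent\textbf{Sketch of the proof.}
Fix a minimizing foliation by dense surfaces and make it affine. Two of its calibrations differ by a constant transverse two-form. The calibrations therefore form a finite-dimensional convex set $K=\bigcap_zK_z$, where $K_z$ is a translate of the unit ball of the transverse metric at $z$. A dimension count shows that, for a totally foliated metric, $K$ has interior for a non-null set of planes.

The main step is to show that every boundary point of $K$ lies on the boundary of every $K_z$. A boundary calibration either calibrates a second foliation, or does so infinitesimally. Suppose that it lies in the interior of some $K_z$. Near $z$, the second foliation must then agree with the first, or the infinitesimal deformation must vanish. Unique continuation along the dense leaves excludes both cases. It follows that all the $K_z$ coincide. This produces harmonic forms of constant length, and there are enough of them to force flatness. For Theorem~\ref{thm:spectrum}, the infinitesimal deformations are supplied by the complex lines of the flat metric, and we finish with the equality case of Wirtinger's inequality.
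\medskip

The paper is organized as follows. Section~\ref{sec:prelim} collects facts about the stable norm and two classical theorems. Section~\ref{sec:calibrations} describes the calibrations of one foliation, and Section~\ref{sec:linear} contains the unique continuation arguments. The dimension count is in Section~\ref{sec:full}. We prove Theorems~\ref{thm:main} and~\ref{thm:spectrum} in Section~\ref{sec:proofs}, and Theorem~\ref{thm:local} in Section~\ref{sec:local}. Appendix~\ref{sec:appendix} contains two elementary lemmas.

\section{The stable norm and its calibrations}
\label{sec:prelim}

Until the end of Section~\ref{sec:proofs}, we take $m=2$, $N\ge4$ and $q=N-2$. We identify $H^2(\T^N;\R)$ with the constant two-forms, so the class of a closed form is its average. Mollification shows that $T(\omega)=[\omega]([T])$ for every cycle $T$ and every continuous, weakly closed form $\omega$. Let $\cB$ be the unit ball of the stable norm and $\|\cdot\|_g^*$ the dual norm. A \emph{calibration} is a weakly closed $L^\infty$ two-form of comass at most one almost everywhere.

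The next two lemmas are standard; see \cite{Federer,HL}.

\begin{Lemma}\label{lem:duality}
\textup{(i)} A class $\phi$ contains a calibration if and only if $\|\phi\|_g^*\le1$.

\textup{(ii)} Every cycle can be written as $T(\alpha)=\int\alpha_z(\tau)\,d\nu(z,\tau)$, where $\nu$ is a positive measure of total mass $\Mass_g(T)$ on the bundle of $g$-unit simple bivectors.
\end{Lemma}

\begin{proof}
(i) Mollifying a calibration gives smooth closed forms in the same class, of comass at most $1+o(1)$. Hence $\|\phi\|^*_g\le1$. Conversely, regard integrable bivector fields $\sigma$ as currents, normed by their mass. If $\|\phi\|_g^*\le1$, the functional $\sigma\mapsto\phi(\int\sigma\,dz)$ has norm at most one on the closed fields. A Hahn--Banach extension is an $L^\infty$ form of comass at most one. It vanishes on smooth boundaries, so it is closed, and it agrees with $\phi$ on constant fields.

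(ii) Continuous forms, with the comass norm, embed isometrically in the continuous functions on this bundle. By the Hahn--Banach and Riesz theorems, $T$ is given by a signed measure of total variation $\Mass_g(T)$. Replace its negative part by its image under $\tau\mapsto-\tau$.
\end{proof}

\begin{Lemma}\label{lem:pointwise}
In a Euclidean space, let $\tau_0$ be a unit simple bivector with plane $P$, and let $\chi=\langle\tau_0,\cdot\rangle$. A two-form $\omega$ with $\omega(\tau_0)=1$ has comass one if and only if
\[
 \omega=\chi+\Psi,\qquad \iota_v\Psi=0\ \text{ for } v\in P,
\]
and $\Psi$ has comass at most one. If $\Psi$ has comass at most $1-c$, where $0<c<1$, then
\begin{equation}\label{eq:strict}
 1-\omega(\tau)\ge\tfrac c2|\tau-\tau_0|^2
\end{equation}
for every unit simple $\tau$.
\end{Lemma}

\begin{proof}
Write $\omega(u,v)=\langle Su,v\rangle$. The comass of $\omega$ is the operator norm of the skew map $S$. If this norm is one and $\omega(\tau_0)=1$, then $S$ rotates $P$ by a right angle, and so preserves its orthogonal complement. This proves the first assertion. For the second, write $\omega=(1-c)\bigl(\chi+\frac{\Psi}{1-c}\bigr)+c\chi$ and use $1-\chi(\tau)=\frac12|\tau-\tau_0|^2$.
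\end{proof}

For $a\ne0$, the \emph{face} dual to $a$ is
\[
 \cN_a=\{\phi:\|\phi\|_g^*\le1,\ \phi(a)=\|a\|_g\}.
\]
It is the subdifferential of the stable norm at $a$, so it depends only on the values of the norm near $a$. If $a$ is simple with plane $P$, let $P^\perp\subset(\R^N)^*$ be the annihilator of $P$ and set $E_a=\Lambda^2P^\perp$. We say that $\cN_a$ is \emph{full} if it contains a nonempty open subset of a translate of $E_a$.

We use the following two theorems, from \cite[Theorem~14.11]{GH} and \cite{Aronszajn}.

\begin{Th}[Gottschalk--Hedlund]\label{thm:GH}
Let $R$ be a minimal homeomorphism of a compact metric space, and let $c$ be a continuous function whose sums $\sum_{j<k}c\circ R^j$ are uniformly bounded. Then $c=u\circ R-u$ for a continuous function $u$.
\end{Th}

\begin{Th}[Aronszajn]\label{thm:UC}
Let $w$ be a smooth vector-valued function on a connected Riemannian manifold, with $|\Delta w|\le C(|w|+|dw|)$ locally. If $w$ vanishes on a nonempty open set, then $w=0$.
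\end{Th}

\section{Calibrations of a totally irrational foliation}
\label{sec:calibrations}

In this section and the next, $e$ is a foliated class whose plane $P$ is totally irrational. We replace $g$ by $\Phi^*g$, which changes neither the stable norm nor the set of foliated classes. The minimizing foliation is then affine.

Write $e=e_1\wedge e_2$ and $D_i=\partial_{e_i}$. Fix a complement $Q$ of $P$, and linear coordinates $x^1,x^2,y^1,\dots,y^q$ adapted to $P\oplus Q$, with $dx^i(e_j)=\delta^i_j$. Set
\[
 \gamma_{ij}=g(e_i,e_j),\qquad \mu=|e|_g,\qquad \tau_0=e/\mu,\qquad \chi=g(\tau_0,\cdot).
\]
Thus $\|e\|_g=\int\mu\,dz$, and $\chi$ is the characteristic form of the foliation, as in \cite{Rummler}. The \emph{transverse metric} on $Q$ is $G_z(u,v)=g_z(u^\perp,v^\perp)$, where $u^\perp$ is the part of $u$ that is $g_z$-orthogonal to $P$. For $\psi\in E_e$, let $\|\psi\|_z$ be its $g_z$-comass. This is also its comass as a form on $(Q,G_z)$.

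\subsection{The set of calibrations}

\begin{Lemma}\label{lem:calibrations}
Let $\omega_0$ be a calibration in a class $\phi_0\in\cN_e$. Then $\omega_0=\chi+\Psi_0$, where $\Psi_0:\T^N\to E_e$ is continuous, and smooth along every leaf. The calibrations whose classes lie in $\cN_e$ are exactly the forms $\omega_0+\psi$ with $\psi\in K$, where
\begin{equation}\label{eq:K}
 K=\bigcap_{z\in\T^N}K_z,\qquad
 K_z=\{\psi\in E_e:\|\Psi_0(z)+\psi\|_z\le1\}.
\end{equation}
In particular, $\cN_e=\phi_0+K$.
\end{Lemma}

\begin{proof}
We have $\omega_0(e)\le\mu$, and both sides have integral $\|e\|_g$. Hence $\omega_0(\tau_0)=1$ almost everywhere, and Lemma~\ref{lem:pointwise} gives $\omega_0=\chi+\Psi_0$ with $\Psi_0$ taking values in $E_e$. Since $\iota_{e_i}\Psi_0=0$ and $d\omega_0=0$, Cartan's formula gives
\begin{equation}\label{eq:transport}
 D_i\Psi_0=-\iota_{e_i}d\chi.
\end{equation}
Therefore, for each $t\in P$,
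\begin{equation}\label{eq:cocycle}
 \Psi_0(z+t)-\Psi_0(z)=c_t(z):=-\int_0^1(\iota_td\chi)(z+st)\,ds
\end{equation}
for almost every $z$. The function $c_t$ is smooth, so it is bounded everywhere by $2\|\Psi_0\|_{L^\infty}$.

As $P$ is totally irrational, we can choose $t\in P$ with $\xi(t)\notin\Z$ for every nonzero integer covector $\xi$. Translation by $t$ is then minimal and ergodic. The sums of $c_t$ along its orbits are the functions $c_{kt}$, so Theorem~\ref{thm:GH} applies to each component. We obtain a continuous $u$ such that $\Psi_0-u$ is invariant, hence constant almost everywhere. Thus $\Psi_0$ has a continuous representative. For it, \eqref{eq:cocycle} holds for all $z$ and $t$, which gives smoothness along the leaves.

If $\chi+\Psi$ is another calibration with class in $\cN_e$, then \eqref{eq:transport} gives $D_i(\Psi-\Psi_0)=0$. The leaves are dense, so $\Psi-\Psi_0$ is constant. By Lemma~\ref{lem:pointwise}, for a constant $\psi\in E_e$ the closed form $\omega_0+\psi$ is a calibration exactly when $\psi\in K$. The last assertion follows from Lemma~\ref{lem:duality}.
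\end{proof}

We call the calibration $\chi+\Psi$ \emph{strict at $z$} if $\|\Psi(z)\|_z<1$, and \emph{degenerate at $z$} otherwise. The set where it is strict is open.

For the rest of this section and in the next, we assume that $\cN_e$ is full, and we choose $\phi_0$ in its relative interior. Then $0$ is an interior point of $K$. For some $s>0$ we have $s\Psi_0(z)\in K$ for all $z$, and so
\begin{equation}\label{eq:uniform}
 \max_z\|\Psi_0(z)\|_z<1.
\end{equation}

\subsection{Transverse flatness}

\begin{Prop}\label{prop:transverse}
Suppose that $\omega_0+\psi$ is degenerate everywhere, for every $\psi\in\partial K$. Then $\Psi_0$ is constant, $\chi$ is closed, and the norm $\|\cdot\|_z$ does not depend on $z$. Moreover, the following hold.

\textup{(i)} If $q\ge3$, then $G$ is constant, and every form in $P^\perp$ is harmonic and has constant length.

\textup{(ii)} If $q=2$, then $\det G$ is constant. The form $\vartheta=\sqrt{\det G}\,dy^1\wedge dy^2$ is harmonic, and its self-dual and anti-self-dual parts have constant length.
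\end{Prop}

\begin{proof}
The origin is interior to the convex bodies $K\subset K_z$. By assumption, each ray from the origin leaves both bodies at the same point. Hence $K_z=K$ for all $z$. The body $K_z$ is the unit ball of $\|\cdot\|_z$ centered at $-\Psi_0(z)$, and a compact set has at most one center of symmetry. Thus $\Psi_0$ and $\|\cdot\|_z$ are constant, and $\chi=\omega_0-\Psi_0$ is closed.

If $q\ge3$, then $G$ is constant by Lemma~\ref{lem:areas}, applied to the dual inner products on $P^\perp$. For $\alpha\in P^\perp$ we have $*\alpha=\pm\chi\wedge*_G\alpha$, where $*_G\alpha$ is a constant form. So $*\alpha$ is closed, which proves (i). If $q=2$, then $\|dy^1\wedge dy^2\|_z=(\det G)^{-1/2}$. The form $\vartheta$ is therefore closed, simple, and of unit length, and $*\vartheta=\pm\chi$. This proves (ii).
\end{proof}

\section{Linearization and unique continuation}
\label{sec:linear}

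Fix $\psi\in K$, and write
\[
 \omega=\omega_0+\psi=\chi+\Psi,\qquad \phi=\phi_0+\psi.
\]
In this section we assume that the open set $U$ on which $\omega$ is strict is nonempty. We show that $\omega$ calibrates no other foliation, even infinitesimally.

\subsection{Other foliations}

\begin{Lemma}\label{lem:far}
If $a$ is foliated and $\phi(a)=\|a\|_g$, then $a$ is a positive multiple of $e$.
\end{Lemma}

\begin{proof}
Let $\mathcal F$ be the minimizing foliation of $a$. Its cycle has full support and $\omega$ is continuous, so $\omega$ restricts to the area form on every leaf of $\mathcal F$. In particular, these leaves are minimal, as are the affine leaves. By \eqref{eq:strict}, $\mathcal F$ is tangent to $P$ on $U$.

Fix $z\in U$, and let $\mathcal D\subset P$ be the largest open disc centered at $0$ such that $\mathcal F$ is tangent to $P$ along $z+\mathcal D$. Suppose that $\mathcal D\ne P$, and let $t_0\in\partial\mathcal D$. By continuity, $\mathcal F$ is tangent to $P$ at $z+t_0$. Its plaque through this point is therefore the graph of a $Q$-valued function $v$, over a neighborhood of $t_0$. Near $t_0$, the connected integral surface $z+\mathcal D$ lies in this plaque, so $v$ vanishes on an open set.

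Both $v$ and $0$ solve the minimal surface system. Its principal part is scalar, given by the inverse of the induced metric. Hence $|\Delta v|\le C(|v|+|dv|)$, where $\Delta$ is the Laplacian of the graph of $v$. Theorem~\ref{thm:UC} shows that $v=0$ near $t_0$. As this holds at every point of $\partial\mathcal D$, the disc was not maximal.

Thus $\mathcal F$ is tangent to $P$ along a dense leaf, and hence everywhere. Its class is then a multiple of $e$, and the multiple is positive because $\phi(a)>0$.
\end{proof}

\subsection{Nearby simple classes}

For $A=(A_1,A_2)\in Q^2$, set
\[
 e(A)=(e_1+A_1)\wedge(e_2+A_2).
\]
Every simple bivector near $e$ is a positive multiple of some $e(A)$ with $A$ small. Note that
\begin{equation}\label{eq:quadratic}
 \psi(e(A))=\psi(A_1,A_2)=O(|A|^2).
\end{equation}
Expanding the Gram determinant of $e_1+B_1,e_2+B_2$ gives, uniformly in $z$,
\begin{equation}\label{eq:expansion}
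 0\le|e(B)|_{g_z}-\omega_z(e(B))=\tfrac12\cQ_z(B,B)+O(|B|^3),
\end{equation}
where
\begin{equation}\label{eq:Q}
 \cQ_z(B,B')=\sum_{i,j}\mu\gamma^{ij}G(B_i,B'_j)-\Psi(B_1,B_2')+\Psi(B_2,B_1').
\end{equation}
This symmetric form is positive semidefinite and continuous in $z$. By \eqref{eq:strict}, it is positive definite for $z\in U$.

\begin{Prop}\label{prop:near}
There is $c>0$ such that, for all sufficiently small $A$,
\[
 \|e(A)\|_g-\phi(e(A))\ge c|A|^2.
\]
\end{Prop}

\begin{proof}
Suppose not. Then there are $A^k\ne0$ with $\epsilon_k=|A^k|\to0$ and $A^k/\epsilon_k\to A$, for which the left side is $o(\epsilon_k^2)$. Choose a minimizing cycle in the class $e(A^k)$, and represent it by a measure $\nu_k$ as in Lemma~\ref{lem:duality}. Then
\begin{equation}\label{eq:defect}
 \int(1-\omega(\tau))\,d\nu_k=o(\epsilon_k^2).
\end{equation}
By \eqref{eq:quadratic}, the same integral for $\omega_0$ is $O(\epsilon_k^2)$. Hence \eqref{eq:strict} and \eqref{eq:uniform} give
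\begin{equation}\label{eq:tilt}
 \int|\tau-\tau_0|^2\,d\nu_k\le C\epsilon_k^2.
\end{equation}

\emph{Step 1: the limiting tilt.} Decompose
\[
 \tau=\lambda e+b_1\wedge e_2+e_1\wedge b_2+\tau'',
 \qquad b=(b_1,b_2)\in Q^2,\quad \tau''\in\Lambda^2Q.
\]
For simple $\tau$ near $\tau_0$ we have $\tau=\lambda e(b/\lambda)$, with $\lambda$ bounded above and away from zero. It follows that, for all unit simple $\tau$,
\begin{equation}\label{eq:components}
 |b|\le C|\tau-\tau_0|,\qquad |\tau''|\le C|\tau-\tau_0|^2.
\end{equation}
Pass to a subsequence along which the projections of $\nu_k$ and of $\epsilon_k^{-1}b\,\nu_k$ to $\T^N$ converge weakly. Let $\bar\nu$ be the first limit. By \eqref{eq:tilt}, $\tau_0\bar\nu$ is a cycle in the class $e$. Testing with $d(f\,dx^i)$ shows that $\bar\nu/\mu$ is invariant under translation along $P$. Since $P$ is totally irrational, $\bar\nu=\mu\,dz$. By \eqref{eq:tilt} and the Cauchy--Schwarz inequality, the second limit is $\beta\,dz$ with $\beta\in L^2(\T^N;Q^2)$. From $\int\tau\,d\nu_k=e(A^k)$ we get
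\begin{equation}\label{eq:mean}
 \int_{\T^N}\beta\,dz=A\ne0.
\end{equation}
For smooth $f$, testing the cycles with $d(f\,dy^l)$ and using \eqref{eq:components} gives
\[
 \int(D_1f\,b_2^l-D_2f\,b_1^l)\,d\nu_k=O(\epsilon_k^2).
\]
Dividing by $\epsilon_k$ and passing to the limit, we obtain
\begin{equation}\label{eq:curl}
 D_1\beta_2=D_2\beta_1
\end{equation}
in the sense of distributions.

\emph{Step 2: the tilt lies in the kernel of $\cQ$.} Fix a small $s>0$. Where $|\tau-\tau_0|\le s$, equation \eqref{eq:expansion} gives
\[
 1-\omega(\tau)=\frac1{2\lambda}\cQ_z(b,b)+O(|b|^3).
\]
By \eqref{eq:defect} and \eqref{eq:tilt},
\[
 \int_{|\tau-\tau_0|\le s}\cQ_z(b,b)\,d\nu_k\le(o(1)+Cs)\epsilon_k^2,
 \qquad
 \int_{|\tau-\tau_0|>s}|b|\,d\nu_k\le\frac{C\epsilon_k^2}{s}.
\]
Let $V:\T^N\to Q^2$ be continuous. The Cauchy--Schwarz inequality for $\cQ$ yields
\[
 \Bigl|\int\cQ_z(\beta,V)\,dz\Bigr|
 =\lim_{k\to\infty}\frac1{\epsilon_k}\Bigl|\int\cQ_z(b,V)\,d\nu_k\Bigr|
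 \le C_V\sqrt s.
\]
Letting $s\to0$, we conclude that
\begin{equation}\label{eq:kernel}
 \cQ_z(\beta(z),\cdot)=0\quad\text{for almost every }z.
\end{equation}

\emph{Step 3: unique continuation.} By Fubini's theorem, for almost every $z$ the function $t\mapsto\beta(z+t)$ is in $L^2_{\rm loc}(P)$ and satisfies \eqref{eq:curl} and \eqref{eq:kernel} on $P$. It is therefore the gradient $Dw$ of some $w\in W^{1,2}_{\rm loc}(P;Q)$. Evaluate \eqref{eq:kernel} on $D\zeta$, where $\zeta\in C_c^\infty(P;Q)$. Since $\Psi$ is smooth along the leaf, integration by parts in \eqref{eq:Q} gives
\[
 \int_P\sum_{i,j}\mu\gamma^{ij}G(D_iw,D_j\zeta)
 =\int_P\bigl[(D_1\Psi)(D_2w,\zeta)-(D_2\Psi)(D_1w,\zeta)\bigr].
\]
This is a strongly elliptic system with smooth coefficients, so $w$ is smooth. Multiplying the system by $G^{-1}$ shows that $|\Delta_\gamma w|\le C|Dw|$.

The leaf is dense, so it meets $U$, and there $Dw=0$ by \eqref{eq:kernel}. Theorem~\ref{thm:UC}, applied to $w$ minus a constant, shows that $w$ is constant. Hence $\beta=0$ almost everywhere, contradicting \eqref{eq:mean}.
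\end{proof}

\section{Foliations with a full face}
\label{sec:full}

Let $\Gr\subset\Lambda^2\R^N$ be the set of simple bivectors of Euclidean length one. It is a connected real analytic manifold of dimension $2q$.

\begin{Prop}\label{prop:full}
Suppose that every extreme point of $\cB$ is foliated. Then
\[
 \Gamma=\{a\in\Gr: a\text{ is foliated and }\cN_a\text{ is full}\}
\]
is not a null subset of $\Gr$.
\end{Prop}

\begin{proof}
Identify forms and bivectors by the Euclidean product. The orthogonal complement of $E_a$ is $\R a\oplus T_a\Gr$. Let $\pi_a$ be the orthogonal projection onto this complement. For an integer $\ell\ge1$, consider the compact set
\[
 Z_\ell=\bigl\{(a,\phi):a\in\Gr,\ \phi\in\cN_a,\
 \|b\|_g\le\phi(b)+\ell|b-a|^2\ \text{ for all }b\in\Gr\bigr\}.
\]
Let $a\in\Gr$ be foliated, with conjugacy $\Phi$, and let $\phi\in\cN_a$. The function $b\mapsto\Mass_g(T_{\Phi,b})-\phi(b)$ on $\Gr$ is smooth and nonnegative, and it vanishes at $a$. Since $\|b\|_g\le\Mass_g(T_{\Phi,b})$, the pair $(a,\phi)$ belongs to some $Z_\ell$. Every class of dual norm one attains its maximum on $\cB$ at an extreme point. Hence every such class is the second entry of a pair $(a,\phi)\in\bigcup_\ell Z_\ell$ with $a$ foliated.

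We claim that, for $(a,\phi),(a',\phi')\in Z_\ell$,
\begin{equation}\label{eq:lipschitz}
 |\pi_a\phi-\pi_{a'}\phi'|\le C_\ell|a-a'|.
\end{equation}
The function $u(b)=\phi(b)+\ell|b-a|^2-\phi'(b)$ is nonnegative on $\Gr$, because $\phi'(b)\le\|b\|_g$. Its Hessian is bounded by $C_\ell$, so $|du|^2\le 2C_\ell u$. Also $u(a')\le\ell|a-a'|^2$, because $\phi(a')\le\|a'\|_g=\phi'(a')$. Thus both the value and the differential of $\phi-\phi'$ at $a'$ are $O(|a-a'|)$. This says that $|\pi_{a'}(\phi-\phi')|\le C_\ell|a-a'|$. As $\pi_a$ is smooth in $a$, the claim follows.

The spaces $E_a$ form a vector bundle over $\Gr$, whose total space has dimension
\[
 2q+\binom q2=\binom N2-1.
\]
This is also the dimension of the dual unit sphere. Let $Z_\ell'$ be the image of $Z_\ell$ in this bundle under $(a,\phi)\mapsto(a,\phi-\pi_a\phi)$. By \eqref{eq:lipschitz}, $\phi$ is a Lipschitz function on the compact set $Z'_\ell$. If the fiber of $Z_\ell'$ over $a$ has positive measure in $E_a$, then the convex set $\cN_a$ is full.

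Suppose that $\Gamma$ is null. A point of $Z'_\ell$ over a foliated class lies either over $\Gamma$ or in a fiber of measure zero. By Fubini's theorem, these points form a null set. The dual unit sphere is then a countable union of Lipschitz images of null sets of its own dimension, which is impossible.
\end{proof}

\section{Proofs of the main theorems}
\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
A flat metric on $\T^N$ is the pullback of a constant metric by a diffeomorphism homotopic to the identity, so it is totally foliated. Conversely, let $g$ be totally foliated in dimension two. Then every extreme point of $\cB$ is foliated, and in particular simple. The planes that are not totally irrational form a null set. By Proposition~\ref{prop:full}, the set $\Gamma'$ of totally irrational elements of $\Gamma$ is not null.

\medskip
\noindent\emph{Boundary calibrations are degenerate everywhere.}
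Fix $e\in\Gamma'$ and use the notation of Section~\ref{sec:calibrations}. Let $\psi\in\partial K$ and $\phi=\phi_0+\psi$. Suppose that $\omega_0+\psi$ is strict somewhere. By Lemma~\ref{lem:far}, the only extreme point of the face $\cB\cap\{\phi=1\}$ is $e/\|e\|_g$. So this face is a single point.

For $t>1$, set $\phi_t=\phi_0+t\psi$. Then $\phi_t(e)=\|e\|_g$, while $\phi_t\notin\cN_e$ because $t\psi\notin K$. Hence $\|\phi_t\|_g^*>1$, and there is an extreme point $a_t$ of $\cB$ with $\phi_t(a_t)>1$. Any limit of $a_t$ as $t\downarrow1$ lies in the face above, so $a_t\to e/\|e\|_g$. Since $a_t$ is simple, it is a positive multiple of $e(A^t)$, with $A^t\to0$. Proposition~\ref{prop:near} and \eqref{eq:quadratic} now give
\[
 c|A^t|^2\le\|e(A^t)\|_g-\phi(e(A^t))<(t-1)\psi(e(A^t))\le C(t-1)|A^t|^2.
\]
This is impossible for $t$ close to $1$. Therefore Proposition~\ref{prop:transverse} applies to every $e\in\Gamma'$. The conjugacies act trivially on cohomology, so its conclusions about harmonic representatives hold for the original metric.

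\medskip
\noindent\emph{The case $N\ge5$.}
For $\alpha\in(\R^N)^*$, let $h_\alpha$ be the harmonic one-form in its class. Fix $z,z'\in\T^N$ and consider the quadratic form
\[
 p(\alpha)=|h_\alpha(z)|_g^2-|h_\alpha(z')|_g^2.
\]
It vanishes on $P^\perp$ whenever $P$ is the plane of an element of $\Gamma'$. The squared norm of $p|_{P^\perp}$ is a real analytic function on $\Gr$, so it vanishes identically. Thus $p=0$, and every harmonic one-form has constant length. A basis of harmonic one-forms is then a closed coframe with constant Gram matrix. Its local primitives are coordinates in which $g$ is constant, so $g$ is flat. This last step is well known; see \cite{NV}.

\medskip
\noindent\emph{The case $N=4$.}
Let $h_a=h_a^++h_a^-$ be the harmonic two-form Poincar\'e dual to $a$, split into its self-dual and anti-self-dual parts. For $e\in\Gamma'$, the form $h_e$ corresponds to a multiple of $\vartheta$, so $h_e^\pm$ have constant length. By analyticity, as above, the same holds for every simple class.

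Given a self-dual harmonic form $h^+$, choose an anti-self-dual harmonic form $h^-$ with the same $L^2$ norm. The class of $h^++h^-$ has square zero, so it is dual to a simple class. Hence $h^+$ has constant length, and the same argument applies to anti-self-dual forms. Since $b^+=b^-=3$, both $\Lambda^+$ and $\Lambda^-$ have orthonormal frames of closed forms. By Lemma~\ref{lem:frames}, $g$ is flat.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:spectrum}}

\begin{proof}
Use the notation of Section~\ref{sec:calibrations}. After scaling $e$, we may take the coordinates $x,y$ to be $g_0$-orthonormal, and we orient $\T^N$ by them. The stable norm of $g_0$ is dual to its comass norm. The face $\cN_e$ is the same for $g$ and $g_0$, so it is full by Lemma~\ref{lem:pointwise}. We take $\phi_0=dx^1\wedge dx^2$. Then $K$ is the unit ball of the $g_0$-comass in $E_e$.

Let $\psi\in\partial K$, and choose $g_0$-orthonormal $A_1,A_2\in Q$ with $\psi(A_1,A_2)=1$. For small $s$,
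\[
 \|e(sA)\|_g=\|e(sA)\|_{g_0}=1+s^2=(\phi_0+\psi)(e(sA)).
\]
By Proposition~\ref{prop:near}, $\omega_0+\psi$ is degenerate everywhere, so Proposition~\ref{prop:transverse} applies. As $K$ is centered at the origin, $\Psi_0=0$. Thus $\chi$ is a closed form in the class $dx^1\wedge dx^2$, and $\|\cdot\|_z$ is the $g_0$-comass. It follows that $G=g_0|_Q$ if $q\ge3$, and that $\det G=1$ if $q=2$. In both cases,
\begin{equation}\label{eq:volume}
 dV_g=\chi\wedge dy^1\wedge\dots\wedge dy^q,\qquad \Vol(g)=\Vol(g_0).
\end{equation}

\medskip
\noindent\emph{Four-dimensional slices are flat.}
We use Wirtinger's inequality as in Gromov's stable systolic inequality; see \cite{BK}. Let $\Theta=dy^3\wedge\dots\wedge dy^q$, with $\Theta=1$ if $q=2$. Let $W$ be the four-plane on which $y^3,\dots,y^q$ vanish, oriented by $x^1,x^2,y^1,y^2$. The form $\Theta$ has $g$-length one. For a two-form $\omega$ of $g$-comass at most one, the normal form of $\omega|_W$ gives
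\begin{equation}\label{eq:wirtinger}
 \omega\wedge\omega\wedge\Theta\le2\,dV_g.
\end{equation}
Equality holds exactly when $\omega|_W$ is self-dual and of length $\sqrt2$, for the metric $g|_W$.

Let $\Lambda_0^+$ be the three-dimensional space of constant forms in $x^1,x^2,y^1,y^2$ that are self-dual for $g_0|_W$. Let $S$ be a small neighborhood of
\[
 \sigma_+=dx^1\wedge dx^2+dy^1\wedge dy^2
\]
in its sphere of radius $\sqrt2$. Each $\sigma\in S$ is the K\"ahler form of a complex structure $J$ on $W$. It calibrates $e_1\wedge Je_1$ for $g_0$, and this class is close to $e$. The two stable norms agree near that class, so $\|\sigma\|_g^*=1$. Choose a $g$-calibration $\omega_\sigma$ in the class $\sigma$, taking $\omega_{\sigma_+}=\chi+dy^1\wedge dy^2$.

For bounded closed forms, $\int\omega\wedge\omega'\wedge\Theta$ depends only on the classes. By \eqref{eq:volume},
\[
 \int\omega_\sigma\wedge\omega_\sigma\wedge\Theta=2\Vol(g_0)=2\Vol(g).
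\]
So equality holds in \eqref{eq:wirtinger} almost everywhere.

Choose a basis $\sigma_1=\sigma_+,\sigma_2,\sigma_3$ of $\Lambda_0^+$ in $S$, and define $\Omega(\sum c_i\sigma_i)=\sum c_i\omega_{\sigma_i}$. For $\sigma\in S$, the form $\eta=\omega_\sigma-\Omega(\sigma)$ has class zero, and $\eta|_W$ is self-dual. Therefore
\[
 0=\int\eta\wedge\eta\wedge\Theta=\int\bigl|\eta|_W\bigr|_g^2\,dV_g,
\]
and $\Omega(\sigma)|_W$ has length $\sqrt2$ almost everywhere. Apply this to a countable dense subset of $S$. At almost every point, the linear map $\sigma\mapsto\Omega(\sigma)|_W$ preserves length on an open cone, so it is an isometry onto the self-dual forms. The same argument applies to anti-self-dual forms, starting from $\chi-dy^1\wedge dy^2$.

By Fubini's theorem, these forms restrict to weakly closed forms on almost every slice $X=z+W$ of $\R^N$. Lemma~\ref{lem:frames} shows that $(X,g)$ is flat and that $\chi|_X$ is parallel. If $q=2$, this proves that $g$ is flat.

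\medskip
\noindent\emph{The case $q\ge3$.}
The gradients $Y_l=\nabla y^l$ form an orthonormal frame normal to the leaves. Since $\chi|_X$ is parallel, the leaves contained in $X$ are flat and totally geodesic in $X$. The field $Y_1$ is tangent to $X$, so the second fundamental form of these leaves in $(\R^N,g)$ is orthogonal to $Y_1$. By continuity, and by permuting the $y^l$, all leaves are flat and totally geodesic. Thus $\nabla^2y^l$ vanishes on $P\times P$.

The normal distribution is the kernel of the closed form $\chi$, so it is integrable. Also $dy^j([Y_k,Y_l])=0$ for all $j$. Hence $[Y_k,Y_l]=0$. Together with the constancy of $g(Y_k,Y_l)$, this gives, for every vector $v$,
\[
 2\nabla^2y^l(v,Y_k)=g([Y_k,Y_l],v)=0.
\]
So the $Y_l$ are parallel. The curvature tensor vanishes when one argument is normal, and it vanishes on $P$ by the Gauss equation. Therefore $g$ is flat.

Finally, $g$ is isometric to a constant metric $g_1$ by a diffeomorphism homotopic to the identity. The metrics $g_1$ and $g_0$ give the same area to all simple bivectors near $e$. By Lemma~\ref{lem:areas}, $g_1=g_0$.
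\end{proof}

\section{Local rigidity in arbitrary codimension}
\label{sec:local}

We now prove Theorem~\ref{thm:local}. As in \cite{MNS}, we show that the traces of the perturbation over rational planes are superlinearly small, and conclude by interpolation. Here the areas of the minimizers are not prescribed. The estimate comes instead from an approximate calibration, built with the inverse leafwise Laplacian as in \cite{NguyenKAM}.

For $g$ close to $g_0$, solve $\Delta_g(z^\alpha+u^\alpha)=0$ with $u$ periodic and of average zero. By elliptic estimates, $z\mapsto z+u(z)$ is a diffeomorphism close to the identity. At the cost of increasing $r_0$, we may therefore assume that the standard coordinates are harmonic. Write $g=\bar g+h$, where $\bar g$ is the average of $g$, and set $\delta=\|h\|_{C^{N+3}}\le1$. Lengths and traces refer to $\bar g$ unless indicated otherwise. Constants depend only on $N$ and $g_0$. The harmonic coordinate condition gives
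\begin{equation}\label{eq:gauge}
 \operatorname{div}h-\tfrac12\,d\tr h=O(\delta^2).
\end{equation}

\begin{Lemma}\label{lem:radon}
Let $P$ be an $m$-plane spanned by integer vectors of length at most $L$, where $L\ge1$. Suppose that the minimizing integral cycles in $[T_P]$ cover $\T^N$. Then, for every nonzero integer covector $\xi$ that vanishes on $P$,
\[
 |\tr_P\widehat h(\xi)|\le CL^3\delta^{1+\kappa},\qquad \kappa=\frac1{m+1}.
\]
\end{Lemma}

\begin{proof}
We may assume $\delta>0$. Let $e=e_1\wedge\dots\wedge e_m$, with $e_i$ an orthonormal basis of $P$, and let $e^*$ be the dual $m$-form. Put $\mu=|e|_g$, let $f(z)$ be the average of $\mu$ over $z+T_P$, and set $f_0=\min f$. Then $\|f-1\|_{C^1}\le C\delta$, and the area $|T_P|$ is at most $CL^m$.

An integer covector that does not vanish on $P$ has a restriction to $P$ of length at least $1/L$. By Fourier series, there is therefore a function $u$ with
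\[
 \sum_iD_i^2u=\mu-f,\qquad \|u\|_{C^2}\le CL^2\delta.
\]
The closed form
\[
 \omega=f_0e^*+d\Bigl(\sum_i(D_iu)\,\iota_{e_i}e^*\Bigr)
\]
satisfies $\omega(e)=\mu-(f-f_0)$ and $|\omega-e^*|\le CL^2\delta$. For a unit simple $m$-vector $\tau$, write
\[
 |\tau|_g-\omega(\tau)=\tfrac12|\tau-e|^2+R(\tau),\qquad
 R(\tau)=|\tau|_g-1-(\omega-e^*)(\tau).
\]
The function $R$ is $CL^2\delta$-Lipschitz in $\tau$, and $R(e)=f-f_0$. Completing the square gives
\begin{equation}\label{eq:approx}
 |\tau|_g-\omega(\tau)\ge f-f_0-CL^4\delta^2.
\end{equation}

Let $\Sigma$ be a minimizer whose support contains a maximum point $z$ of $f$. Comparison with an affine torus gives $\Mass_g(\Sigma)\le f_0|T_P|=\Sigma(\omega)$. Integrating \eqref{eq:approx} over $\Sigma$, we obtain
\[
 \int(f-f_0)\,d\|\Sigma\|\le CL^{m+4}\delta^2.
\]
Set $o=\max f-f_0\le C\delta$. For a small constant $c$, we have $f-f_0\ge o/2$ on the ball of radius $\rho=co/\delta$ about $z$. By the monotonicity formula \cite[\S17]{Simon}, $\Sigma$ has mass at least $c'\rho^m$ in this ball. Hence $o^{m+1}\le CL^{m+4}\delta^{m+2}$, and so $o\le CL^3\delta^{1+\kappa}$.

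For $\xi$ as in the statement, $|\widehat\mu(\xi)|=|\widehat f(\xi)|\le o$. The lemma follows from $\mu=1+\frac12\tr_Ph+O(\delta^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Fix an integer covector $\xi\ne0$, and let $H=\ker\xi$. Since $1\le m<\dim H$, a symmetric tensor $S$ on $H$ whose trace over every $m$-plane is zero must vanish. Hence
\begin{equation}\label{eq:injective}
 |S|\le C\max_{P\subset H}|\tr_PS|.
\end{equation}
The hyperplane $H$ is spanned by integer vectors of length at most $C|\xi|$. Thus each of its points is within $C|\xi|$ of $H\cap\Z^N$. Multiply an orthonormal basis of an $m$-plane in $H$ by $M|\xi|$, and round to $H\cap\Z^N$. For large $M$, this gives an $m$-plane at distance at most $C/M$ from the first, spanned by integer vectors of length at most $(M+C)|\xi|$. Fixing $M$ large, we may restrict the maximum in \eqref{eq:injective} to such planes, at the cost of doubling the constant. Lemma~\ref{lem:radon} then gives
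\[
 \bigl|\widehat h(\xi)|_H\bigr|\le C|\xi|^3\delta^{1+\kappa}.
\]
Let $n$ be a unit normal to $H$. By \eqref{eq:gauge}, both $\widehat h(\xi)(n,\cdot)|_H$ and $\widehat h(\xi)(n,n)-\tr_H\widehat h(\xi)$ are $O(\delta^2)$. Therefore $|\widehat h(\xi)|\le C|\xi|^3\delta^{1+\kappa}$. As $\widehat h(0)=0$, it follows that
\[
 \|h\|_{H^{-N-3}}\le C\delta^{1+\kappa}.
\]
Put $\theta=\kappa/(1+\kappa)$, and define $r$ by $2N+3=(1-\theta)(-N-3)+\theta r$. Sobolev embedding and interpolation yield
\[
 \delta\le C\|h\|_{H^{2N+3}}
 \le C\|h\|_{H^{-N-3}}^{1-\theta}\|h\|_{H^r}^\theta
 \le C\delta\|h\|_{H^r}^\theta.
\]
For $r_0$ large and $\varepsilon$ small, we have $C\|h\|_{H^r}^\theta<1$. Then $\delta=0$, and $g$ is flat.
\end{proof}

\appendix

\section{Two elementary lemmas}
\label{sec:appendix}

\begin{Lemma}\label{lem:areas}
Two inner products on a space of dimension at least three are equal if they give the same area to all simple bivectors in a nonempty open subset of the simple cone.
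\end{Lemma}

\begin{proof}
The squared area of $u\wedge v$ is a polynomial in $(u,v)$, so the areas agree for all $u,v$. Diagonalize one inner product with respect to the other. The positive eigenvalues satisfy $\lambda_i\lambda_j=1$ for $i\ne j$. As there are at least three of them, they all equal one.
\end{proof}

The next lemma also follows from Hitchin's criterion for hyperk\"ahler metrics \cite[Lemma~6.8]{Hitchin}.

\begin{Lemma}\label{lem:frames}
Let $X$ be an oriented Riemannian four-manifold. Suppose that $\Lambda^+$ and $\Lambda^-$ have measurable orthonormal frames consisting of weakly closed forms. Then $X$ is flat, and these forms are parallel.
\end{Lemma}

\begin{proof}
The forms are also coclosed, so they are harmonic and smooth. The map $SO(4)\to SO(3)\times SO(3)$ is a covering. Hence there is locally an orthonormal coframe $\theta^1,\dots,\theta^4$ whose standard bases of $\Lambda^\pm$ are the given frames, up to signs. All the forms $\theta^i\wedge\theta^j$ are then closed.

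Wedging $d(\theta^i\wedge\theta^j)=0$ with $\theta^i$ gives $d\theta^i\wedge\theta^i\wedge\theta^j=0$ for every $j$. So $d\theta^i\wedge\theta^i=0$, and $d\theta^i=\lambda_i\wedge\theta^i$ for some one-form $\lambda_i$. Now $(\lambda_i+\lambda_j)\wedge\theta^i\wedge\theta^j=0$. Fix $l$. For the three indices $i\ne l$, the coefficients of $\theta^l$ in $\lambda_i$ have vanishing pairwise sums, so they are zero. Thus $d\theta^i=0$, and local primitives of the $\theta^i$ are Euclidean coordinates.
\end{proof}

\end{document}
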